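\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\ms}[1]{\|#1\|_{\rm ms}}
\newcommand{\Her}{\operatorname{Re}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}

\title{Multilevel random rounding\\ for Hamiltonian simulation with sixth-root $T$-count}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
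We study the number of $T$ gates needed to implement the time evolution of an $n$-qubit Hamiltonian that is a sum of $L$ local Pauli or Majorana terms, with arbitrary coefficients of total magnitude $\lambda$. The best general bound that is linear in the time $t$ is $\tO((n+\sqrt L)\lambda t)$. It multiplies the optimal number of calls to a block encoding by the optimal cost of one call. We show that this product can be beaten. A randomized, measurement-free circuit achieves error $\epsilon$ with
$\tO(n+\sqrt L+L^{1/3}(\lambda t)^{2/3}+(\sqrt n+L^{1/6})\lambda t)$
$T$ gates, with polylogarithmic dependence on $1/\epsilon$. For electronic structure in an arbitrary basis of $n$ spin orbitals and $\lambda t\ge n^2$, the cost drops from $\tO(n^2\lambda t)$ to $\tO(n^{2/3}\lambda t)$, with no sparsity or low-rank assumption. The same bounds hold for energy estimation. For $L\ge n^3$ and $\lambda t\le L^{1/4}$, the worst-case cost at high precision is optimal up to logarithmic factors.
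\end{abstract}

\section{Introduction}
We consider the fault-tolerant simulation of an $n$-qubit Hamiltonian given classically as
\begin{equation}\label{ham}
H=\sum_{j=1}^L c_jP_j,\qquad c_j>0,\qquad \lambda:=\sum_{j=1}^L c_j .
\end{equation}
Here each $P_j$ is a Hermitian Pauli string, which may carry a minus sign. We assume that the terms are \emph{$k$-local} in one of two senses:
\begin{itemize}
\item[(Q)] every $P_j$ acts nontrivially on at most $k$ qubits;
\item[(F)] up to a phase, every $P_j$ is a product of at most $k$ of the Majorana operators $\gamma_1,\dots,\gamma_{2n}$, which are fixed, pairwise anticommuting Pauli strings.
\end{itemize}
No geometry or degree bound is assumed, and every Pauli sum satisfies (Q) with $k=n$. Given $t>0$ and $\epsilon\in(0,1/2)$, we seek a random Clifford+$T$ circuit $\mathcal U$, with ancillas, such that
\begin{equation}\label{goal}
\E\,\big\|\mathcal U(\ket0\otimes\psi)-\ket0\otimes e^{-\ii Ht}\psi\big\|^2\le\epsilon^2
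\qquad\text{for every unit vector }\psi .
\end{equation}
This is a bound on the norm of a positive operator, so it also holds when $\psi$ is entangled with a reference system. In particular, the averaged channel is within $2\epsilon$ of the ideal evolution in diamond norm. Our cost measure is the \emph{$T$-count}, the standard proxy for cost on an error-corrected computer. We write $\tau:=\max\{1,\lambda t\}$, and treat $k$ as a constant in this introduction.

The leading example is electronic structure. A Hamiltonian with one- and two-body interactions among $n$ spin orbitals satisfies (F) with $k=4$ and $L=O(n^4)$. Estimating its energy to precision $\eta$ corresponds to $\tau\approx\lambda/\eta$, so both $L$ and $\tau$ are large.

Product formulas apply all $L$ terms in every time step \cite{CSTWZ}. Qubitization \cite{LC,GSLW} makes $\tO(\tau)$ calls to a block encoding of $H/\lambda$, which is optimal for black-box access, and Babbush et al.\ \cite{Babbush} compiled one call with $\tO(n+L)$ $T$ gates. Low, Kliuchnikov and Schaeffer \cite{LKS} showed that a table with $L$ entries can be read coherently with $\tO(\sqrt L)$ $T$ gates. With this lookup, Berry et al.\ \cite{Berry19} obtained the $T$-count
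\begin{equation}\label{old}
\tO\big((n+\sqrt L)\,\tau\big);
\end{equation}
see also \cite{Lee,Liu}. Randomized compilation \cite{Campbell,WBC} removes the dependence on $L$ but costs at least order $\tau^2$. Composite methods \cite{HW} combine it with product formulas when the coefficients decay.

Further gains in chemistry have come from the structure of molecular integrals \cite{vonBurg,Lee,LowSA}. Tensor hypercontraction \cite{Lee} reaches $\tO(n)$ $T$ gates per call, with its own normalization in place of $\lambda$, if the integrals have a factorization of rank $\tO(n)$. Since merely selecting an orbital costs order $n$, this has been described as the lowest possible scaling in second quantization \cite{Rubin}.

Without such structure, the cost of one call cannot be reduced. Square-root $T$-counts are optimal for state preparation \cite{LKS,GKW}, and sparse data are treated in \cite{Li}. Recently, Ma, Joven and Liu \cite{MJL} proved that block-encoding a general one- and two-body fermionic Hamiltonian requires $\Omega(n^2)$ $T$ gates. They deduced the cost of simulation when every call is compiled separately. These results leave open whether the evolution as a whole must pay the product \eqref{old}. Can one keep the linear dependence on time and yet spend polynomially fewer than $\sqrt L$, or even fewer than $n$, $T$ gates per unit of $\lambda t$?

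We answer both questions affirmatively. Firstly, we develop a multilevel rounding method (MRM) that achieves \eqref{goal} with $\tO(k\Phi)$ $T$ gates, where
\begin{equation}\label{Phi}
\Phi:=n+\sqrt L+L^{1/3}\tau^{2/3}+\big(\sqrt n+L^{1/6}\big)\tau .
\end{equation}
This is never worse than \eqref{old}, up to logarithms. For $L\ge n^3$ and $\tau\ge\sqrt L$ it equals $\tO(L^{1/6}\tau)$, which is smaller than both \eqref{old} and $\tau^2$ by a factor of order $L^{1/3}$ or more. Secondly, we obtain the same bound for energy estimation. For arbitrary two-electron integrals and long times, the cost per unit of $\tau$ is $\tO(n^{2/3})$, sublinear in the number of orbitals. Thirdly, a counting argument shows that the additive term $\sqrt L$ is necessary. We do not prove that the exponent $1/6$ is optimal.

The method rounds the coefficients at random, one binary digit at a time. This writes $H$ as a telescoping sum of logarithmically many corrections. A correction with $M$ terms has independent random signs, so on any fixed state its size is only about $\lambda/\sqrt M$. We block-encode it at this scale, after which it has to be called only about $\tau/\sqrt M$ times. The main step is to make one call cost $\tO(M^{2/3})$ $T$ gates when $M\ge n^3$. To this end, a single lookup selects a whole sequence of $M^{1/3}$ small rotations among $M^{1/3}$ candidates, and two nested finite differences turn these sequences back into a sum.

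Several ingredients come from earlier work. Digit-by-digit rounding is classical in discrepancy theory \cite{BS}. The telescoping sum is that of multilevel Monte Carlo \cite{Giles}, which was used in \cite{ML} to reduce the sampling cost of randomized simulation. Random sparsification of Hamiltonians appears in \cite{OWC}, finite differences of product formulas in \cite{SY}, and the advantage of fixing the input state in \cite{CHKT}. Rotations programmed from a lookup are used in \cite{LKS,vonBurg}, and our routing follows the constructions of universal circuits and oblivious machines \cite{Valiant,PF}. The corrections are recombined with transducers \cite{BJY}, whose recent development is discussed in Section~\ref{sec:multi}.

Section~\ref{sec:main} states the algorithms and the main results. Section~\ref{sec:multi} treats the deterministic part of the method, which calls different block encodings at different rates. Section~\ref{sec:analysis} proves the main results, and Section~\ref{sec:end} lists what remains open.

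\subsection{Notation and terminology}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\Her B:=(B+B^\dagger)/2$. The notation $\tO$ hides a fixed polynomial in $\log(2nL\tau/\epsilon)$. For a random operator $X$ we use the norm
\[
\ms X:=\|\E X^\dagger X\|^{1/2}=\max_{\|\psi\|=1}\big(\E\|X\psi\|^2\big)^{1/2}.
\]

A \emph{rotation} is a unitary $e^{\ii\theta Q}$, where $\theta$ is real and $Q$ is a Pauli string of any weight, possibly the identity. As in \cite{Litinski}, we describe circuits as products of rotations. The \emph{size} of a circuit is its number of rotations, and we convert to Clifford+$T$ gates only at the end. Inversion preserves size. Adding a control qubit doubles it, because the controlled version of $e^{\ii\theta Q}$ is $e^{\ii\theta I\otimes Q/2}e^{-\ii\theta Z\otimes Q/2}$. Every gate on at most three qubits has size $O(1)$, and every state of a $D$-level register can be prepared exactly with size $O(D)$ \cite{Mottonen}.

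There are two kinds of ancillas. \emph{Work qubits} start in $\ket0$ and return there exactly, whatever the state of the other qubits, and we omit them from the notation. The others are \emph{flags}, and the \emph{block} of a circuit $U$ is its compression $\bra0U\ket0$ on the flags. We say that $U$ \emph{$\delta$-implements} a unitary $W$ if $\|U\ket0\psi-\ket0W\psi\|\le\delta$ for all unit $\psi$. Such errors add under composition, even when flags are shared.

We call $U$ an \emph{$\alpha$-encoding} of a Hermitian $A$ if $\Her\bra0U\ket0=A/\alpha$. One more flag allows us to increase $\alpha$. Conjugating $\ket0\bra1\otimes U+\ket1\bra0\otimes U^\dagger$ by a Hadamard gate on the new qubit gives a Hermitian unitary whose block is $A/\alpha$. We use the following standard results.

\begin{lemma}\label{lem:std}
Let $0<\delta<1/2$, and let the given circuits have at most $f$ flags.
\begin{itemize}
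\item[a)] \textup{\cite{KMM}} A circuit of size $R\ge1$ on $w$ qubits can be $\delta$-implemented with $O(R\log(R/\delta))$ $T$ gates, $O(Rw+R\log(R/\delta))$ Clifford gates and $O(1)$ more ancillas.
\item[b)] \textup{\cite{CW}} Given circuits with blocks $B_1,\dots,B_q$ and sizes $R_1,\dots,R_q$, and complex weights $w_j$, there is a circuit with block $\sum_j w_jB_j/\sum_j|w_j|$, size $O(\sum_j(R_j+\log 2q))$ and $O(\log 2q)$ more ancillas.
\item[c)] \textup{\cite{LC}, \cite[Theorem 58]{GSLW}} Given an $\alpha$-encoding of $A$ and $|\theta|\alpha\le1$, one can $\delta$-implement $e^{\ii\theta A}$ with $O(\log(1/\delta))$ controlled calls to the encoding and its inverse, and $\poly(f,\log(1/\delta))$ further rotations and ancillas.
\item[d)] \textup{\cite[Theorem 28]{GSLW}} Suppose that the block $B$ of $U$ satisfies $\|\beta B-W\|\le\delta^2$ for a unitary $W$ and a known $\beta\ge1$. Then $W$ can be $O(\delta)$-implemented with $O(\beta)$ calls to $U$ and $U^\dagger$, $O(\beta(f+1))$ further rotations and $O(f+1)$ further ancillas.
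\end{itemize}
\end{lemma}

Part a) follows from the single-qubit result of \cite{KMM}, because $O(w)$ Clifford gates conjugate any rotation to a single-qubit gate.

\section{Algorithms and main results}\label{sec:main}
Subsection~\ref{sec:mrm} presents MRM for time evolution. Subsection~\ref{sec:chem} applies it to energy estimation and electronic structure, and Subsection~\ref{sec:lower} gives the lower bound.

\subsection{MRM for time evolution}\label{sec:mrm}
Let $p$ be the least positive integer such that
\begin{equation}\label{defp}
2^p\ge 2^{10}p^4L^{3/2}\tau/\epsilon .
\end{equation}
Then $p=\tO(1)$. Consider the central difference weights
\[
w_q:=\frac{(-1)^{q+1}(p!)^2}{q\,(p-q)!\,(p+q)!}\quad(0<|q|\le p),\qquad
\Lambda:=4p\sum_q|w_q| .
\]
They give the derivative at $0$ of the polynomial interpolant on the nodes $-p,\dots,p$. Hence, for $0\le m\le 2p$, the sum $\sum_qw_qq^m$ equals $1$ if $m=1$ and $0$ otherwise. Also $w_{-q}=-w_q$, $|w_q|\le1$ and $w_1\ge1/2$, so $4\le\Lambda\le8p^2$.

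For a list $Y=(Y_1,\dots,Y_K)$ of Hermitian operators and a scale $\nu>0$, define
\begin{equation}\label{defD}
U_Y(z):=e^{\ii zY_K}\cdots e^{\ii zY_1},\qquad
\cD_\nu(Y):=\Her\Big[-4\ii p\nu\sum_q w_q\,U_Y\Big(\frac{q}{4p\nu}\Big)\Big].
\end{equation}
Thus $\cD_\nu(Y)$ is a finite difference approximation of $\sum_sY_s$. The moduli of its coefficients sum to $\Lambda\nu$. Therefore $\|\cD_\nu(Y)\|\le\Lambda\nu$, and Lemma~\ref{lem:std}b) turns circuits for the $2p$ products into a $\Lambda\nu$-encoding of $\cD_\nu(Y)$. For the empty list, $\cD_\nu(Y)=0$.

Algorithm~\ref{alg:enc} applies \eqref{defD} twice to encode a sum with random signs. Algorithm~\ref{alg:mrm} is the complete method.

\begin{algorithm}[ht]
\caption{Encoding a sum with random signs}\label{alg:enc}
\begin{algorithmic}
\State \textbf{Input:} $X=a\sum_{j\in\cS}\xi_jP_j$ with $a>0$, $\xi_j=\pm1$ and $1\le M:=|\cS|\le L$.
\State Set $x=\max\{\sqrt M,M/\tau\}$ and $\nu=\Lambda ax$.
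\State \textbf{if} $M\le n$, \textbf{return} a $\Lambda\nu$-encoding of $\cD_\nu((a\xi_jP_j)_{j\in\cS})$.
\State Set
\begin{equation}\label{params}
K=\max\big\{n,\lfloor\min\{x^{2/3},\sqrt M\}\rfloor\big\},\qquad
b=\big\lfloor\min\{K,x/\sqrt K\}\big\rfloor,\qquad G=\lceil M/(bK)\rceil .
\end{equation}
\State Independently of the signs, split the terms $a\xi_jP_j$ into $G$ nonempty groups.
\State Split group $g$, again independently of the signs, into rows $Y_{g,1},\dots,Y_{g,b}$ of length at most $K$.
\State For each $g$, use Lemma~\ref{lem:mux} to encode $\widetilde X_g=\sum_{r=1}^b\cD_{a\sqrt K}(Y_{g,r})$.
\State \textbf{Output:} the circuit for a $\Lambda\nu$-encoding of $\cD_\nu(\widetilde X_1,\dots,\widetilde X_G)$, in which every exponential of an $\widetilde X_g$ is $(4^{-p}/G)$-implemented by Lemma~\ref{lem:std}c).
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{The multilevel rounding method (MRM)}\label{alg:mrm}
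\begin{algorithmic}
\State \textbf{Input:} $H$ as in \eqref{ham}, $t$ and $\epsilon$.
\State Set $a_\ell=\lambda2^{-\ell}$ for $0\le\ell\le p$, and $c_j^{(p)}=a_p\lfloor c_j/a_p\rfloor$ for all $j$.
\For{$\ell=p,\dots,1$}
\State Let $\cS_\ell=\{j:\ c_j^{(\ell)}/a_\ell\text{ is odd}\}$, and draw independent uniform signs $\xi_{\ell,j}$.
\State Set $c_j^{(\ell-1)}=c_j^{(\ell)}-a_\ell\xi_{\ell,j}$ for $j\in\cS_\ell$, and $c_j^{(\ell-1)}=c_j^{(\ell)}$ otherwise.
\State Apply Algorithm~\ref{alg:enc} to $X_\ell=a_\ell\sum_{j\in\cS_\ell}\xi_{\ell,j}P_j$, and let $\widehat X_\ell$ be the operator it encodes.
\EndFor
\State Let $\cS_0=\{j:\ c_j^{(0)}\ne0\}$, and encode $X_0=\sum_jc_j^{(0)}P_j$ by Lemma~\ref{lem:std}b).
\State \textbf{if} $|\cS_\ell|>6p\,2^\ell$ for some $0\le\ell\le p$, \textbf{return} the empty circuit.
\State Use Theorem~\ref{thm:multi} to $(\epsilon/3)$-implement $e^{-\ii\widehat Ht}$, where $\widehat H=X_0+\sum_{\ell\ge1}\widehat X_\ell$ and empty levels are omitted.
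\State \textbf{Output:} this circuit, compiled with error $\epsilon/3$ by Lemma~\ref{lem:std}a).
\end{algorithmic}
\end{algorithm}

Our main result is proved in Subsection~\ref{sec:pfmain}.

\begin{theorem}\label{thm:main}
Let $H$ in \eqref{ham} satisfy \textup{(Q)} or \textup{(F)}, and let $\Phi$ be given by \eqref{Phi}. The output of Algorithm~\ref{alg:mrm} satisfies \eqref{goal}. Every circuit that it can output has $\tO(k\Phi)$ $T$ gates and $\tO(L^{1/3}+(L/\tau)^{2/3})$ ancillas. Its number of Clifford gates is at most $\tO(k\Phi)$ times its number of qubits.
\end{theorem}

To see where the exponent comes from, take $n^3\le M\le\tau^2$. A group contains $bK$ terms but has an encoding of size $\tO(b+K)$. The normalization of this encoding is about $ab\sqrt K$, and it must not exceed the scale $a\sqrt M$ of the whole correction. The choice $b=K=M^{1/3}$ gives total size $\tO(M^{2/3})$, and $\tau/\sqrt M$ calls then cost $\tO(M^{1/6}\tau)$.

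As in other randomized simulation methods, the input in \eqref{goal} must not depend on the sampled circuit. An individual circuit need not be accurate in operator norm.

\subsection{MRM for energy estimation and electronic structure}\label{sec:chem}
The guarantee \eqref{goal} is strong enough for MRM to be used as a subroutine.

\begin{corollary}\label{cor:qpe}
Let $H$ be as in Theorem~\ref{thm:main}, let $0<\eta\le\lambda$, and put $\tau=\lambda/\eta$. There is a random circuit with $\tO(k\Phi)$ $T$ gates that takes one copy of a state $\psi$ and outputs a number. This number can be coupled with the outcome of an exact measurement of $H$ on $\psi$ so that the two differ by at most $\eta$ with probability at least $1-\epsilon$.
\end{corollary}

Now consider any Hamiltonian with one- and two-body interactions among $n$ spin orbitals. Each ladder operator has the form $(\gamma\pm\ii\gamma')/2$. Hence (F) holds with $k=4$, with $L=O(n^4)$, and with $\lambda$ at most the sum of the moduli of the original coefficients. The $T$-count in Theorem~\ref{thm:main} and Corollary~\ref{cor:qpe} becomes
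\[
\tO\big(n^2+n^{4/3}\tau^{2/3}+n^{2/3}\tau\big).
\]
For $L=\Theta(n^4)$ and $\tau\ge n^2$, the costs compare as follows, up to logarithmic factors.
\begin{center}
\begin{tabular}{lccc}
\hline
 & $T$ gates & qubits & Clifford gates\\ \hline
Sparse qubitization \cite{Berry19,Lee} & $n^2\tau$ & $n^2$ & $n^4\tau$\\
MRM & $n^{2/3}\tau$ & $n^{4/3}$ & $n^2\tau$\\ \hline
\end{tabular}
\end{center}
Thus the saving in $T$ gates is not paid for by more qubits or more Clifford gates. The comparison is asymptotic and concerns arbitrary coefficients. For particular molecules, the methods of \cite{vonBurg,Lee,LowSA} have smaller effective normalizations and may well be cheaper.

\subsection{Necessity of the additive term}\label{sec:lower}
The coefficients must be loaded at least once. The next result is a version of the usual counting bound \cite{LKS,GKW,MJL}, and is proved in Subsection~\ref{sec:pflower}.

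\begin{proposition}\label{prop:lower}
Let $P_1,\dots,P_L$ be traceless Pauli strings that are distinct up to sign, and let $\epsilon\le1/(6L)$. There are signs such that, for $H=\sum_j\pm P_j$ and $t=1/(4L)$, every random Clifford+$T$ circuit satisfying \eqref{goal} has a realization with at least $\sqrt{L/3}-2n$ $T$ gates.
\end{proposition}

If $L\ge n^3$ and $\tau\le L^{1/4}$, then $\Phi=O(\sqrt L)$. So for fixed $k$, large $n$ and $\epsilon=1/(6L)$, the worst-case $T$-count over instances with $\lambda t\le\tau$ is $\sqrt L$, up to logarithms, throughout $1\le\tau\le L^{1/4}$. In this range the whole evolution costs about as much as one lookup.

\section{Multirate simulation of a sum of encodings}\label{sec:multi}
This section shows how to simulate a sum while calling each encoding in proportion to its own normalization.

\begin{theorem}\label{thm:multi}
For $\ell=1,\dots,m$, let $A_\ell$ have an $\alpha_\ell$-encoding of size $R_\ell$ with at most $f$ flags. Let $\alpha=\sum_\ell\alpha_\ell$, $t>0$ and $0<\delta<1/2$. Then $\exp(-\ii t\sum_\ell A_\ell)$ can be $\delta$-implemented with size
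\[
\kappa\sum_{\ell=1}^m(1+\alpha_\ell t)(1+R_\ell),\qquad
\kappa=\poly\big(m,f,\log((2+\alpha t)/\delta)\big),
\]
using at most $\kappa$ ancillas besides the work qubits of the encodings.
\end{theorem}

Low \cite{Low19} proved such a bound with an overhead exponential in $m$. Our proof uses the transducers of Belovs, Jeffery and Yolcu \cite{BJY}, including their device of buffering the inputs of a rarely called oracle, and the Cayley transducer of Chen et al.\ \cite{CGWZ}. Related results on linear combinations and transfer functions appear in \cite{An,Low26}. We claim no novelty for the number of calls. We give a full proof because we also have to bound the size of everything between the calls.

\subsection{Reduction to the Cayley transform}\label{sec:cay}
Increase each $\alpha_\ell$ to $\lceil4\alpha_\ell t\rceil/t$ and update $\alpha$. Then each $\alpha_\ell t$ is a positive integer, the operator $h:=\sum_\ell A_\ell/\alpha$ has norm at most $1/4$, and the target is $(e^{-\ii h})^{\alpha t}$. Define
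\[
\Cay(h):=(I-\ii h)(I+\ii h)^{-1}.
\]
The unitary $\ii\Cay(h)$ is a $1$-encoding of $\sigma:=2h(I+h^2)^{-1}$, and $\|\sigma\|\le1/2$. Moreover $h=\sum_{j\ge0}g_j\sigma^{2j+1}$, where the $g_j$ are the coefficients of $(1-\sqrt{1-\sigma^2})/\sigma$. They are positive and sum to $1$.

Truncate this series after $O(\log(\alpha t/\delta))$ terms, and encode each power as a product of Hermitian encodings on separate flags. Parts b) and c) of Lemma~\ref{lem:std} then give a $\delta/(2\alpha t)$-implementation of $e^{-\ii h}$. Its numbers of controlled calls to $\Cay(h)^{\pm1}$, of other rotations and of ancillas are polynomial in $\log(\alpha t/\delta)$. From now on these ancillas are part of the system.

To remove controls and inverses, adjoin two selector qubits and replace $A_\ell$ by $\frac12(Z_1-Z_2)\otimes A_\ell$. This operator has an $\alpha_\ell$-encoding of size $O(1+R_\ell)$. Depending on the selector, the new Cayley transform acts as the old one, as its inverse, or as the identity, and the selector state $\ket{00}$ gives the identity. Keeping the names $A_\ell$ and $h$, we are left with the task of $(\delta/2)$-implementing
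\begin{equation}\label{defW}
W=W_{N-1}\Cay(h)\cdots W_1\Cay(h)\,W_0\Cay(h).
\end{equation}
Here the circuits $W_r$ repeat with some period $N_0$, and $N=N_0\alpha t$. Both $N_0$ and the sizes of the $W_r$ are polynomial in $\log(\alpha t/\delta)$.

\subsection{The algorithm}
Let $V_\ell$ be a Hermitian unitary with block $A_\ell/\alpha_\ell$, all on a common set of flags. Introduce a \emph{level} register, and define an isometry and two projectors by
\[
J\psi:=\sum_\ell\sqrt{\alpha_\ell/\alpha}\,\ket\ell\ket0\psi,\qquad \Pi:=JJ^\dagger,\qquad\Pi^\perp:=I-\Pi .
\]
For a positive integer $s$ to be chosen below, set
\[
d_\ell:=\lfloor\alpha/\alpha_\ell\rfloor,\qquad B:=128mN,\qquad D:=sB,\qquad
\omega(z)=\sum_{j<D}\omega_jz^j:=\Big(\frac1B\sum_{j=0}^{B-1}z^j\Big)^s .
\]
Note that $1\le d_\ell\le\alpha t\le N$. Add a \emph{cell} register with values $0,\dots,D-1$ and a \emph{stage} register with values $0,\dots,N$. On all registers but the cell, define the unitary
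\begin{equation}\label{defS}
S:=\ii\,I\otimes\Pi^\perp-\ii\sum_{r<N}\ket{r+1}\bra r\otimes JW_rJ^\dagger+\ket0\bra N\otimes\Pi .
\end{equation}

\begin{algorithm}[ht]
\caption{Multirate implementation of \eqref{defW}}\label{alg:multi}
\begin{algorithmic}
\State \textbf{Input:} a state $\psi$. Prepare $D^{-1/2}\sum_{j<D}\ket j\ket NJ\psi$.
\For{$j=0,\dots,D-1$}
\State Apply $S$, controlled on the cell being $0$.
\State If the stage is $N$, decrement the cell modulo $D$.
\State If the stage is below $N$ and the level is $\ell$, decrement cells $0,\dots,d_\ell-1$ modulo $d_\ell$.
\State For each $\ell$ with $d_\ell\mid j+1$, apply $V_\ell$, controlled on stage below $N$ and level $\ell$.
\EndFor
\State \textbf{Output:} undo the preparation of $\|\omega\|_2^{-1}\sum_j\omega_j\ket j$, of $\ket N$, and of the level state in $J$.
\end{algorithmic}
\end{algorithm}

\subsection{Convergence of the multirate method}
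The block of Algorithm~\ref{alg:multi}, suitably rescaled, converges geometrically in $s$.

\begin{proposition}\label{prop:filter}
Let $\beta=\sqrt D\,\|\omega\|_2$. Then $1\le\beta\le\sqrt s$, and $\beta$ times the block of Algorithm~\ref{alg:multi} is within $B2^{-s}$ of $W$.
\end{proposition}

\begin{proof}
The bounds on $\beta$ follow from $\sum_j\omega_j=1$ and $0\le\omega_j\le1/B$.

We omit the factor $D^{-1/2}$. At stage $N$, the vector initially in cell $j$ visits cell $0$ only in iteration $j$, and it ends in cell $j$. For $r<N$, let $o_r^j$ and $v_r^j$ be the components in cell $0$ and stage $r$ just before and just after $S$ is applied in iteration $j$. The level-$\ell$ part of $v_r^j$ returns to cell $0$ after $d_\ell$ iterations, during which $V_\ell$ is applied exactly once. Hence \eqref{defS} gives
\[
\psi_0^j=\psi,\qquad v_r^j=J\psi_r^j+\ii\Pi^\perp o_r^j,\qquad
\psi_{r+1}^j=-\ii W_rJ^\dagger o_r^j,\qquad (o_r^j)_\ell=V_\ell\,(v_r^{j-d_\ell})_\ell ,
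\]
where $v_r^j=0$ for $j<0$. The final component at stage $N$ is $\sum_j\ket jJ\psi_N^j$. So $\beta$ times the block maps $\psi$ to $\sum_j\omega_j\psi_N^j$.

Extend the recursion to all $j\ge0$ and pass to generating functions. With
\[
V(z):=\sum_\ell\ket\ell\bra\ell\otimes z^{d_\ell}V_\ell,\qquad
C(z):=-\ii J^\dagger V(z)\big(I-\ii\Pi^\perp V(z)\big)^{-1}J,
\]
we obtain $\sum_j\psi_N^jz^j=F(z)\psi/(1-z)$, where $F(z):=W_{N-1}C(z)\cdots W_0C(z)$ is rational. We bound $F$ on two discs.

First let $|z|<1$. For a vector $\phi$, let $v$ solve $v=J\phi+\ii\Pi^\perp V(z)v$. Then
\[
\|C(z)\phi\|^2+\|\Pi^\perp v\|^2=\|V(z)v\|^2\le\|v\|^2=\|\phi\|^2+\|\Pi^\perp v\|^2,
\]
so $\|C(z)\|\le1$ and $\|F(z)\|\le1$. We also have $(I-\ii V(z))v=J(I+C(z))\phi$ and $J^\dagger v=\phi$. This yields the identity of rational functions
\[
C(z)=\cR(z)^{-1}-I,\qquad
\cR(z):=\sum_\ell\frac{\alpha_\ell}{\alpha}\,\bra0(I-\ii z^{d_\ell}V_\ell)^{-1}\ket0 .
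\]
Since $V_\ell^2=I$, we have $\cR(1)=(I+\ii h)/2$. Thus $C(1)=\Cay(h)$ and $F(1)=W$.

Next let $|z-1|\le\rho:=1/(16mN)=8/B$. Then $|z^{d_\ell}-1|\le2d_\ell\rho\le1/8$. The eigenvalues of $V_\ell$ are $\pm1$, and $|(1\mp\ii\zeta)^{-1}-(1\mp\ii)^{-1}|\le|\zeta-1|$ when $|\zeta-1|\le1/8$. Therefore
\[
\|\cR(z)-\cR(1)\|\le2\rho\sum_\ell\frac{\alpha_\ell d_\ell}{\alpha}\le2m\rho=\frac1{8N}.
\]
As $\|\cR(1)^{-1}\|\le2$, it follows that $\|\cR(z)^{-1}\|\le8/3$ and $\|C(z)-C(1)\|\le1/N$. Hence $\|F(z)\|\le(1+1/N)^N\le e$.

Consequently $E(z):=(F(z)-W)/(1-z)$ has no pole on the union of the two closed discs. Its $j$th Taylor coefficient $E_j$ maps $\psi$ to $\psi_N^j-W\psi$. The boundary $\Gamma$ of the union has length at most $4\pi$, and on it $1\le|z|\le2$ and $|z-1|\ge\rho$. Thus, on $\Gamma$,
\[
\|E(z)\|\le\frac4\rho=\frac B2,\qquad
|\omega(1/z)|=\Big|\frac{1-z^{-B}}{B(1-z^{-1})}\Big|^s\le\Big(\frac4{B\rho}\Big)^s=2^{-s}.
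\]
By Cauchy's formula, $\sum_j\omega_jE_j=\frac1{2\pi\ii}\oint_\Gamma E(z)\,\omega(1/z)\,\frac{dz}z$ has norm at most $B2^{-s}$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:multi}.}
Take $s$ to be a sufficiently large multiple of $\log(B/\delta)$. By Proposition~\ref{prop:filter} and Lemma~\ref{lem:std}d), $O(\sqrt s)$ runs of Algorithm~\ref{alg:multi} and its inverse $(\delta/2)$-implement $W$.

In one run, the state preparations have size $O(D)$, and $V_\ell$ is called at most $D/d_\ell\le2D\alpha_\ell/\alpha$ times. To apply $S$, undo the preparation of the level state, so that $\Pi$ tests whether the level and the flags are all zero. Given the result of this test, $S$ consists of phases, a choice among the $N_0$ circuits $W_r$ according to $r\bmod N_0$, and a modular increment. The cell shifts are modular arithmetic as well. So apart from the calls to the $V_\ell$, each iteration has size $\poly(m,f,\log(\alpha t/\delta))$. The claim follows from $D=128\,smN_0\,\alpha t$. \qed

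\section{Analysis of MRM}\label{sec:analysis}
We need two technical results. The first shows that \eqref{defD} recovers a sum of independent centered terms at the scale of its standard deviation. The bound does not involve the dimension.

\begin{lemma}\label{lem:lin}
We have $\cD_\nu(-Y)=-\cD_\nu(Y)$. Moreover, let $Y_1,\dots,Y_K$ be independent random Hermitian operators with $\E Y_s=0$, $\|Y_s\|\le\nu$ and $\sum_s\ms{Y_s}^2\le\nu^2$. Then
\[
\Big\|\cD_\nu(Y)-\sum_sY_s\Big\|_{\rm ms}\le2\Lambda\nu\,4^{-p}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $U_{-Y}(z)=U_Y(-z)$ and $w_{-q}=-w_q$.

Let $|z|\le1/(2\nu)$ and $y=\operatorname{Im}z$. Since $\|2yY_s\|\le1$,
\[
\E\,(e^{\ii zY_s})^\dagger e^{\ii zY_s}=\E\,e^{-2yY_s}\preceq\E\,(I-2yY_s+4y^2Y_s^2)\preceq\big(1+4y^2\ms{Y_s}^2\big)I .
\]
By independence we may apply this to one factor at a time, which gives $\ms{U_Y(z)}^2\le e^{4y^2\nu^2}\le e$. Write $U_Y(z)=\sum_mU_mz^m$. Cauchy's formula and the triangle inequality give $\ms{U_m}\le2(2\nu)^m$.

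In the bracket in \eqref{defD}, the powers $m\le2p$ contribute exactly $-\ii U_1=\sum_sY_s$. All nodes have modulus at most $1/(4\nu)$, so the other powers contribute at most $\Lambda\nu\sum_{m>2p}2\cdot2^{-m}=2\Lambda\nu4^{-p}$ in the norm $\ms\cdot$. The adjoint of the bracket is the same bracket for the reversed list, so it satisfies the same estimate. Averaging the two proves the lemma.
\end{proof}

The second result says that a choice among $b$ sequences of $K$ rotations costs about $b+K$ rather than $bK$, once $K\ge n$.

\begin{lemma}\label{lem:mux}
Fix $\theta\in\mathbb R$. Let each of $U_1,\dots,U_b$ be a product of at most $K$ rotations $e^{\ii\theta P}$ about signed $k$-local strings $P$. Then the map $\ket r\psi\mapsto\ket rU_r\psi$ has an exact circuit with $O(b)$ work qubits and size
\[
O\big(b\log(2b)+(n+kK)\log(2K)\log^2(2n)\big).
\]
\end{lemma}

\begin{proof}
A \emph{template} is a list of pairs $(\phi_s,Q_s)$, each consisting of an angle and a Pauli string. It \emph{realizes} all ordered products $\prod_se^{\ii\chi_s\phi_sQ_s}$ with $\chi_s\in\{0,\pm1\}$. We first construct one short template that realizes every possible $U_r$.

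The \emph{sites} are the $n'=n$ qubits in case (Q) and the $n'=2n$ Majorana operators in case (F). For sites $u\ne v$, consider
\[
e^{\ii\pi X_uX_v/4}e^{\ii\pi Y_uY_v/4}e^{\ii\pi Z_uZ_v/4}\quad\text{in case (Q)},\qquad
e^{\pi\gamma_u\gamma_v/4}\quad\text{in case (F)}.
\]
Each is a product of at most three rotations. Conjugation by it maps signed $k$-local strings to signed $k$-local strings, and exchanges $u$ and $v$ in their supports. Place an optional exchange at each comparator of Batcher's sorting network \cite{Batcher} on the first $w$ sites. This gives a template of length $O(w\log^2(2w))$. For every permutation of these sites, it realizes a unitary $\Omega$ that permutes supports accordingly. The reversed template realizes $\Omega^\dagger$.

We may assume that $K$ is a power of two. Let $R(K)$ be the length needed to realize all products of at most $K$ rotations supported on the first $\min\{n',kK\}$ sites.

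For $K=1$, move the support to an initial segment. In case (Q), also conjugate each factor to $\pm Z_u$ by an optional $\pi/4$ rotation about $X_u$ or $Y_u$. Up to sign, the axis is now one of at most $k+1$ fixed strings. We list all of them with angle $\theta$ and then undo the conjugation. Hence $R(1)=O(k\log^2(2n))$.

For $K>1$, split the product into two halves. Each half $U$ touches at most $kK/2$ sites. Write $U=\Omega^\dagger(\Omega U\Omega^\dagger)\Omega$, where $\Omega$ moves those sites to the front. This shows that
\[
R(K)\le2R(K/2)+O(kK\log^2(2n)),\qquad\text{so}\qquad R(K)=O(kK\log(2K)\log^2(2n)).
\]
One more conjugation, by a network on all $n'$ sites, removes the restriction on the support. The auxiliary unitaries occur in inverse pairs, so no global phase is introduced.

Now let $(\chi_{r,s})_s$ be a setting of this template that realizes $U_r$. Compute the unary representation of $r$ on $b$ work qubits, with size $O(b\log(2b))$. Let $Z_s^{\pm}$ be the product of the Pauli $Z$ operators on those work qubits $r$ for which $\chi_{r,s}=\pm1$. On the unary string of $r$, the operator $(Z_s^--Z_s^+)/2$ has eigenvalue $\chi_{r,s}$. So the two rotations
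\[
\exp(\ii\phi_sZ_s^-\otimes Q_s/2)\,\exp(-\ii\phi_sZ_s^+\otimes Q_s/2)
\]
apply the $s$th factor of $U_r$ for all $r$ at once. Apply these for every $s$ in order, and then uncompute the unary string.
\end{proof}

\subsection{Analysis of the encoding of one level}
We can now bound the error and the size of Algorithm~\ref{alg:enc}.

\begin{proposition}\label{prop:enc}
Suppose that the signs in Algorithm~\ref{alg:enc} are independent and uniform. Its output is a $\Lambda^2ax$-encoding of a Hermitian operator $\widehat X$ such that
\begin{equation}\label{encerr}
\ms{\widehat X-X}\le5\Lambda^2aL^{3/2}4^{-p}.
\end{equation}
For every choice of signs, it has $\tO(1)$ flags and $\tO(x^{2/3})$ work qubits, and its size $R$ satisfies
\begin{equation}\label{encsize}
u\,(1+R)=\tO(k\Phi),\qquad\text{where } u:=x\tau/M=\max\{1,\tau/\sqrt M\}.
\end{equation}
\end{proposition}

\begin{proof}
Note that $\sqrt M\le x\le M$. If $M\le n$, then \eqref{encerr} follows from Lemma~\ref{lem:lin}. In that case $R=\tO(M)$ and $uM\le n+\sqrt n\,\tau$, which gives \eqref{encsize}. So let $M>n$. By \eqref{params},
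\[
n\le K\le M\le x^2,\qquad 1\le b\le K,\qquad b\sqrt K\le x,\qquad\text{and hence}\quad b\le x^{2/3}.
\]

\emph{Error.} Let $X^{(g)}$ be the sum of the $M_g\ge1$ terms of group $g$. Then $\ms{X^{(g)}}=a\sqrt{M_g}$. Every row satisfies the hypotheses of Lemma~\ref{lem:lin} at scale $a\sqrt K$, and at most $M$ rows are nonempty. Thus
\begin{equation}\label{inner}
\sum_g\ms{\widetilde X_g-X^{(g)}}\le2\Lambda aM\sqrt K\,4^{-p}\le2\Lambda aL^{3/2}4^{-p}\le a,
\end{equation}
where the last step uses \eqref{defp}.

The $\widetilde X_g$ depend on disjoint sets of signs, so they are independent. Each is an odd function of its signs by Lemma~\ref{lem:lin}, so $\E\widetilde X_g=0$. By \eqref{inner} and $\Lambda\ge4$, we also have
\[
\|\widetilde X_g\|\le b\Lambda a\sqrt K\le\nu,\qquad
\sum_g\ms{\widetilde X_g}^2\le\sum_g4a^2M_g\le\nu^2 .
\]
A second application of Lemma~\ref{lem:lin} shows that $\cD_\nu(\widetilde X_1,\dots,\widetilde X_G)$ is within $2\Lambda\nu4^{-p}$ of $\sum_g\widetilde X_g$ in the norm $\ms\cdot$. Each product of $G$ exponentials is $4^{-p}$-implemented, which changes the encoded operator by at most $\Lambda\nu4^{-p}$ in operator norm. Adding these two errors to \eqref{inner} and using $\nu\le\Lambda aL$ gives \eqref{encerr}.

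\emph{Size.} Fix a group $g$ and a node $z=q/(4pa\sqrt K)$. Apply Lemma~\ref{lem:mux} to the products $U_{Y_{g,r}}(z)$, between the preparation of the uniform superposition over $r$ and its inverse. The resulting block is $b^{-1}\sum_rU_{Y_{g,r}}(z)$. Combining the $2p$ nodes by Lemma~\ref{lem:std}b) gives an exact $b\Lambda a\sqrt K$-encoding of $\widetilde X_g$, of size $\tO(b+n+kK)=\tO(kK)$.

This normalization is at most $\nu$, and the outer nodes have modulus at most $1/(4\nu)$. By Lemma~\ref{lem:std}c), each of the $2pG$ exponentials therefore has size $\tO(kK)$. They can share their flags and work qubits, which gives the stated ancilla counts. Moreover,
\[
R=\tO(kGK)=\tO\big(k(K+M/b)\big).
\]
From \eqref{params} we have $1/b\le2/K+2\sqrt K/x$ and $1/K\le2x^{-2/3}+2M^{-1/2}$. Since $uM=x\tau$, it follows that
\[
u(K+M/b)\le uK+4\tau x^{1/3}+4u\sqrt M+2\tau\sqrt K .
\]
The right-hand side is $O(\Phi)$, because $M\le L$ and
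\begin{align*}
uK&\le K+\tau K/\sqrt M\le n+\sqrt M+\tau\sqrt K, & u\sqrt M&\le\sqrt M+\tau,\\
\tau x^{1/3}&\le M^{1/6}\tau+M^{1/3}\tau^{2/3}, & \sqrt K&\le\sqrt n+x^{1/3}.
\end{align*}
This proves \eqref{encsize}.
\end{proof}

\subsection{Analysis of MRM for time evolution and energy estimation}\label{sec:pfmain}
\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
By downward induction, $c_j^{(\ell)}$ is a multiple of $a_\ell$ in $[0,\lambda]$, and its mean is $c_j^{(p)}\le c_j$. Hence $\Pr\{j\in\cS_\ell\}\le c_j/a_\ell$ and $\E|\cS_\ell|\le2^\ell$ for $0\le\ell\le p$. For fixed $\ell$, the events $\{j\in\cS_\ell\}$ are independent. The Chernoff bound $\Pr\{|\cS_\ell|\ge v\}\le2^{-v}$, valid for $v\ge6\,\E|\cS_\ell|$, shows that the algorithm returns early with probability at most $(p+1)2^{-6p}$.

\emph{Accuracy.} The operator $\widehat H$ is defined whether or not the algorithm returns early. The rounding steps telescope:
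\[
X_0+\sum_{\ell=1}^pX_\ell=\sum_jc_j^{(p)}P_j ,
\]
and the right-hand side is within $L\lambda2^{-p}$ of $H$. The set $\cS_\ell$ depends only on the signs of levels above $\ell$. So \eqref{encerr} holds for level $\ell$ conditionally on those signs, and therefore also unconditionally. Since $\sum_{\ell\ge1}a_\ell\le\lambda$ and $\Lambda\le8p^2$,
\[
t\,\ms{\widehat H-H}\le\tau L2^{-p}+5\Lambda^2\tau L^{3/2}4^{-p}\le321\,p^4L^{3/2}\tau\,2^{-p}.
\]
For a unit vector $\psi$, Duhamel's formula gives
\[
\big\|(e^{-\ii\widehat Ht}-e^{-\ii Ht})\psi\big\|\le\int_0^t\big\|(\widehat H-H)e^{-\ii Hs}\psi\big\|\,ds .
\]
The vectors $e^{-\ii Hs}\psi$ are deterministic. By Minkowski's inequality, the root mean square of the left-hand side is thus at most $t\ms{\widehat H-H}$. The early return adds at most $2\sqrt{(p+1)2^{-6p}}\le2^{-p}$. By \eqref{defp}, these two contributions sum to at most $322\epsilon/1024<\epsilon/3$. The last two steps of the algorithm add $\epsilon/3$ each, so \eqref{goal} holds.

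\emph{Cost.} Suppose that the algorithm does not return early. For a level $\ell\ge1$ we have $M=|\cS_\ell|\le6p2^\ell$. In the notation of Proposition~\ref{prop:enc}, its normalization satisfies
\[
\alpha_\ell t=\Lambda^2a_\ell xt\le6p\Lambda^2x\tau/M=\tO(u).
\]
Hence $(1+\alpha_\ell t)(1+R_\ell)=\tO(k\Phi)$ by \eqref{encsize}. Level $0$ has normalization at most $6p\lambda$ and size $\tO(1)$, so it contributes $\tO(\tau)$. There are at most $p+1$ levels, each with $\tO(1)$ flags, and $\sum_\ell\alpha_\ell t=\tO(\tau)$. Theorem~\ref{thm:multi} therefore gives a circuit of size $\tO(k\Phi)$. The bound on the ancillas follows from $x^{2/3}\le L^{1/3}+(L/\tau)^{2/3}$, and the gate counts follow from Lemma~\ref{lem:std}a). \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor:qpe}.}
The eigenphases of $e^{-\ii H/\lambda}$ lie in $[-1,1]$. Run standard phase estimation $O(\log(1/\epsilon))$ times on the same system register and take the median. On every eigenspace, and hence on $\psi$, this has error at most $\eta$ with probability at least $1-\epsilon/2$. It uses $\tO(1)$ controlled evolutions, each for time $O(1/\eta)$, and $\tO(1)$ other rotations.

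Replace each evolution by MRM, adding the control before the compilation to Clifford+$T$ gates. The intermediate states of the ideal algorithm are deterministic, and \eqref{goal} allows a reference system, so the root mean square errors add. An error of $\epsilon/\tO(1)$ per call and per other rotation thus changes the output distribution by at most $\epsilon/2$ in total variation. \qed

\subsection{Proof of the lower bound}\label{sec:pflower}
\noindent\textbf{Proof of Proposition~\ref{prop:lower}.}
Let $\|A\|_F^2=2^{-n}\operatorname{tr}A^\dagger A$. For $\xi\in\{\pm1\}^L$, put $A_\xi=\frac1{4L}\sum_j\xi_jP_j$ and $U_\xi=e^{-\ii A_\xi}$. If $\xi\ne\xi'$, then $\Delta=A_\xi-A_{\xi'}$ is traceless, $\|\Delta\|_F\ge1/(2L)$, and
\[
U_{\xi'}^\dagger U_\xi=I-\ii\int_0^1e^{\ii sA_{\xi'}}\Delta\,e^{-\ii sA_\xi}\,ds .
\]
Since $\|A_\xi\|,\|A_{\xi'}\|\le1/4$, the integral is within $\|\Delta\|_F/4$ of $\Delta$. Hence the sine of the angle between the complex lines spanned by $U_\xi$ and $U_{\xi'}$ is at least $3/(8L)$.

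Average \eqref{goal} over a basis. For every $\xi$, some realization then has a block $B_\xi$ with $\|B_\xi-U_\xi\|_F\le\epsilon$. The sine of the angle is a metric on lines, and $2\epsilon<3/(8L)$. So the $2^L$ blocks span distinct lines.

Suppose that all these circuits have at most $m$ $T$ gates. We may pad them to exactly $m$ by acting on an idle ancilla. A $T$ gate equals a CNOT onto a fresh qubit, followed by contraction of that qubit with $\bra0+e^{\ii\pi/4}\bra1$. Projecting ancillas of a stabilizer state onto $\ket0$ leaves a multiple of a stabilizer state. Thus, up to a scalar, the Choi vector of $B_\xi$ is a fixed contraction of a stabilizer state on $w=2n+m$ qubits. There are at most $2^{w(2w+1)}\le2^{3w^2}$ such states, and so $3(2n+m)^2\ge L$. \qed

\section{Concluding remarks}\label{sec:end}
We have shown that the $T$-count of Hamiltonian simulation can be polynomially smaller than the number of queries times the optimal cost of a query. For local Pauli or Majorana Hamiltonians with arbitrary coefficients, the cost per unit of $\lambda t$ falls from $\tO(n+\sqrt L)$ to $\tO(\sqrt n+L^{1/6})$ at long times.

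Three questions remain. Our lower bound is $\sqrt L$ at all times, so the optimality of the exponent $1/6$ is open. Our circuits are random, and we do not know whether one circuit of similar cost can be accurate in operator norm. Finally, we have not optimized the logarithmic factors, and we make no claim about resource estimates for particular molecules.

\end{document}
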